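\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\fc}{\mathfrak c}

\begin{document}

\title[Separation rates for the steady Prandtl equation]
{Classification of the separation rates for the steady Prandtl equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the 2-D steady Prandtl equation with a constant adverse pressure gradient, we prove that whenever Oleinik's solution separates at a point $X^*$, its wall shear is asymptotic to $c(X^*-x)^{\ell/2}$ for some $c>0$ and some integer $\ell\ge1$. We also determine the profile at the separation. No monotonicity, smallness or preparation of the data is assumed. For an arbitrary smooth adverse pressure gradient, we prove the sharp bound $\pa_yu(x,0)\le C(X^*-x)^{1/2}$, and the same classification of rates unless the wall shear vanishes to infinite order. For every such pressure, Goldstein's square-root law holds for an open and dense set of monotone data.
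\end{abstract}

\maketitle

\section{Introduction}

We consider the steady Prandtl system
\begin{equation}\label{eq:P}
\left\{
\begin{aligned}
&u\pa_xu+v\pa_yu-\pa_y^2u+p'(x)=0,\qquad \pa_xu+\pa_yv=0,\qquad x>0,\ y>0,\\
&u|_{x=0}=u_0,\qquad u|_{y=0}=v|_{y=0}=0,\qquad \lim_{y\to\infty}u(x,y)=U(x),
\end{aligned}
\right.
\end{equation}
where $UU'+p'=0$. It models the thin layer in which a slightly viscous steady flow adjusts to the no-slip condition on a wall. Throughout the paper the pressure gradient is adverse:
\begin{equation}\label{eq:adv}
P:=p'\in C^\infty([0,x_0]),\qquad P>0,\qquad U(x)^2=2\int_x^{x_0}P .
\end{equation}
The basic case is $P\equiv1$. We denote the wall shear by
\[
\lambda(x)=\pa_yu(x,0).
\]

As long as $u>0$, \eqref{eq:P} is a parabolic problem in which $x$ acts as time. Oleinik \cite{OS} solved it on a maximal interval $[0,X^*)$, on which $\lambda>0$. One says that the boundary layer \emph{separates} if $\lambda(x)\to0$ as $x\to X^*$. Goldstein \cite{G} proposed the formal expansion
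\begin{equation}\label{eq:Gold}
\lambda(x)=\alpha_1(X^*-x)^{\frac12}+\alpha_2(X^*-x)^{\frac34}+\alpha_3(X^*-x)+\alpha_4(X^*-x)^{\frac54}+\cdots,
\end{equation}
which was later refined by Stewartson \cite{St}. Describing the solution near the separation point is Open Problem 5 in the book of Oleinik and Samokhin \cite[p.~501]{OS}.

Early rigorous results on the existence of a separation point are due to Matsui and Shirota \cite{MS}. E \cite{E} announced a result obtained with Caffarelli: under a structural condition on $u_0$, the functions $\mu^{-1/2}u(X^*-\mu x,\mu^{1/4}y)$ form a compact family. For $P\equiv1$, Dalibard and Masmoudi \cite{DM} proved that $\lambda\sim c(X^*-x)^{1/2}$ for well-prepared monotone data with small wall shear. Shen, Wang and Zhang \cite{SWZ} proved separation for monotone data whose slope near the wall is small enough. For every monotone solution with $X^*<x_0$, they obtained
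\begin{equation}\label{eq:quarter}
\lambda(x)\le C(X^*-x)^{\frac14}.
\end{equation}

Recently Duong, Ghoul, Iyer and Maekawa \cite{DGIM} constructed, for $P\equiv1$ and each integer $\ell\ge1$, a solution with $\lambda\sim c(X^*-x)^{\ell/2}$. They also proved that their solution with $\ell=1$ is stable. They point out that leading terms such as $(X^*-x)^{3/4}$ or $(X^*-x)^{5/4}$ in \eqref{eq:Gold} are not covered by their analysis. The sharp results of \cite{DM,DGIM} concern specially prepared data. For general data, \eqref{eq:quarter} is to our knowledge the best available estimate.

In this paper we determine all the possible rates when $P\equiv1$. For \emph{any} datum in Oleinik's class whose solution separates, there are $c>0$ and an integer $\ell\ge1$ such that, for every $\ep>0$,
\begin{gather*}
\pa_yu(x,0)=c\,(X^*-x)^{\frac\ell2}\Big(1+O\big((X^*-x)^{\frac14-\ep}\big)\Big),\\
u(X^*,y)=\tfrac12y^2+d_\ell\,c^2y^{4\ell}+O(y^{4\ell+1-\ep}),
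\end{gather*}
with an explicit constant $d_\ell\ne0$ (Theorem \ref{thm:class}). Thus the rates constructed in \cite{DGIM} are the only ones. Monotone data always separate (Theorem \ref{thm:sep}), and for them $\ell$ is at most the number of sign changes of $(u_0')^2-2u_0$.

For any pressure satisfying \eqref{eq:adv} and any separating solution, we improve \eqref{eq:quarter} to the optimal estimate
\[
\pa_yu(x,0)\le C(X^*-x)^{\frac12}.
\]
Moreover, either $\lambda\sim c(X^*-x)^{\ell/2}$ for an integer $\ell\geq 1$, or $\lambda$ vanishes to infinite order (Theorem \ref{thm:rate}). Goldstein's law $\ell=1$ holds for an open and dense set of monotone data. It also holds for all monotone data with $u_0''\le p'(0)$, provided that $p''\ge0$ (Theorem \ref{thm:gen}). When $P$ is not constant, we do not know whether infinite order vanishing can occur for exceptional data.

The proofs rest on the quantity $g=(\pa_yu)^2-2Pu$, regarded as a function of $x$ and $\eta=u$. It satisfies a parabolic equation with a Neumann condition, and its trace on the wall is $\lambda^2$. We show by the maximum principle that, near the separation, this equation is a perturbation of the radial heat equation in dimension $\frac12$. The integer $\ell$ is then the order of vanishing of $g$. Since we expand $g$ in the supremum norm up to the wall, no inner expansion is needed.

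Several tools are adapted from other problems. Section 4 uses Caffarelli's compactness and iteration method \cite{Ca}, together with a growth lemma in the spirit of Simon \cite{Si}. Counting intersections with a special solution of higher rate is an idea from the study of type II blow-up; see in particular the classification of Mizoguchi and Souplet \cite{MiS} for the viscous Hamilton--Jacobi equation. Our use of monotone families of data follows the approach of Figalli, Ros-Oton and Serra \cite{FRS} to generic regularity.

Section 2 recalls Oleinik's solution and two changes of variables. Section 3 contains the estimates near the wall. In Section 4 we study the separation rate for a general pressure, and in Section 5 we complete the classification for $P\equiv1$. Section 6 is devoted to genericity.

\section{Oleinik's solution, von Mises and Crocco transformations}

Fix $\alpha_0\in(0,1)$. Let $\cO$ be the set of $u_0\in C_b^{2,\alpha_0}([0,\infty))$ such that
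\begin{gather*}
u_0(0)=0,\qquad u_0'(0)>0,\qquad u_0>0\ \text{ on }(0,\infty),\\
\lim_{y\to\infty}u_0(y)=U(0),\qquad u_0''(y)-P(0)=O(y^2)\ \text{ as }y\to0 .
\end{gather*}
Let $\cK=\{u_0\in\cO\cap C_b^{3,\alpha_0}:u_0'\ge0\}$, which is the class used in \cite{SWZ}. We give both sets the topology of $C_b^1([0,\infty))$. A constant is called \emph{uniform} if it can be taken the same for all data in a neighborhood of the given one.

Part 1 of the following proposition is Oleinik's theorem \cite[Section 2.1]{OS}; see also \cite[Proposition 1.1]{DM}. For part 2, see \cite[Sections 2, 3.1 and 6]{SWZ}.

\begin{proposition}\label{prop:ole}
1. For $u_0\in\cO$, problem \eqref{eq:P} has a unique solution on a maximal interval $[0,X^*)$, $0<X^*\le x_0$, with the following properties on $[0,X]\times[0,\infty)$ for each $X<X^*$. The functions $u,u_y,u_{yy}$ are bounded and continuous, and $u_x,v,v_y$ are locally bounded and continuous. Moreover $u>0$ for $y>0$, $\lambda>0$, and $u\to U$ uniformly as $y\to\infty$.

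2. If $u_0\in\cK$, then $u_y\ge0$. If in addition $X^*<x_0$, then $\lambda(x)\to0$ as $x\to X^*$.
\end{proposition}

In the proofs we write $T=X^*$ and $\tau=u_y$. By \emph{interior estimates} we mean the Krylov--Safonov, $W^{2,1}_p$ and Schauder estimates for uniformly parabolic equations \cite{Li}. They hold up to the final time.

In the von Mises variables $\psi=\int_0^yu\,dy'$ and $w(x,\psi)=u^2$, we have $\pa_y=u\pa_\psi$, $w_\psi=2\tau$, and
\begin{equation}\label{eq:VM}
w_x=\sqrt w\,w_{\psi\psi}-2P,\qquad w(x,0)=0,\qquad w(0,\psi)=w_0(\psi).
\end{equation}
For $x\le X<T$, the function $w$ is comparable to $\min(\psi,1)$. By interior estimates it is smooth for $x,\psi>0$. The function $f=w_x=2(u_{yy}-P)$ is bounded and continuous for $x\le X$, and
\begin{equation}\label{eq:f}
f_x=\sqrt w\,f_{\psi\psi}+\frac{u_{yy}}wf-2P',\qquad f(x,0)=0 .
\end{equation}

In a region adjacent to the wall where $\tau>0$, we may also use the Crocco variables $(x,\eta)$, $\eta=u$. Set
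\[
\theta=\tau^2,\qquad \Psi(x,\eta)=\int_0^\eta\frac{\xi\,d\xi}{\tau(x,\xi)},\qquad K=\Psi_x,\qquad g=\theta-2P\eta .
\]
Then $w(x,\Psi)=\eta^2$ and $u_{yy}=\tau\tau_\eta$, so that
\begin{equation}\label{eq:K}
K=-\frac{w_x}{w_\psi}=\frac P\tau-\tau_\eta,\qquad g_\eta=f=-2\tau K .
\end{equation}
Differentiating the first identity in $\eta$ gives Crocco's equation
\begin{equation}\label{eq:Cro}
\eta\tau_x=\tau^2\tau_{\eta\eta}+P\tau_\eta .
\end{equation}
In terms of $g$, it reads
\begin{equation}\label{eq:g}
\cL g:=g_x-\frac\theta\eta g_{\eta\eta}+\frac{\theta_\eta}{2\eta}g_\eta=-2P'\eta,\qquad
g_\eta(x,0)=0,\qquad g(x,0)=\lambda(x)^2 .
\end{equation}
For $x<T$, the functions $\theta$, $\theta_\eta$ and $K$ are continuous up to $\eta=0$, and $K(x,0)=0$.

\section{Boundary layer separation}

In this section we show that every solution is monotone in a fixed strip along the wall, and that it is close there to the stationary profile $\lambda y+Py^2/2$.

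\begin{theorem}\label{thm:sep}
Let $u_0\in\cO$. There are $y_*,C>0$ such that, for $X^*/2\le x<X^*$ and $0\le y\le y_*$,
\begin{equation}\label{eq:wall}
|u_{yy}-P|\le Cu_y,\qquad e^{-Cy}(\lambda+Py)\le u_y\le e^{Cy}(\lambda+Py).
\end{equation}
The wall shear has a limit as $x\to X^*$. If $u_0\in\cK$, then $X^*<x_0$ and this limit is zero.
\end{theorem}

\subsection{Monotonicity near the wall}

\begin{lemma}\label{lem:mono}
There are uniform constants $y_1,\eta_*,c,C>0$ such that, for $0\le x<T$,
\[
u+|\tau|\le C\quad\text{for }y\ge0,\qquad \tau\ge c\sqrt u\quad\text{for }0\le y\le y_1,\qquad u(x,y_1)\ge2\eta_* .
\]
\end{lemma}

\begin{proof}
We work in the von Mises variables, with $\cD=u\pa_x-(u\pa_\psi)^2$. By \eqref{eq:VM},
\[
\cD\tau=0,\qquad \cD\psi=-\tau,\qquad \cD F(u)=-PF'(u)-\tau^2F''(u).
\]
Fix $y_0>0$ such that $u_0'\ge u_0'(0)/2$ on $[0,y_0]$.

\emph{Step 1.} Given $X<T$, the function $\Pi=\sqrt{1+\psi^2}+Mx$ satisfies $\cD\Pi>0$ for $x\le X$ and $\psi>0$, if $M$ is large. Hence $u-\ep\Pi$ and $\tau-\ep\Pi$ have no maximum with $x,\psi>0$. They have none on the wall either, where their $y$-derivatives are $\lambda$ and $P$. Letting $\ep\to0$, we get $u\le\|u_0\|_\infty$ and $\tau\le\|u_0'\|_\infty$.

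Choose $A$ with $A^2>2\max P$ and $u_0'\ge-A\sqrt{u_0}$. Wherever $\tau+A\sqrt u<0$, we have
\[
\cD(\tau+A\sqrt u)=\tfrac14Au^{-3/2}(\tau^2-2Pu)>0 .
\]
So $\tau+A\sqrt u+\ep\Pi$ has no negative minimum, and $\tau\ge-A\sqrt u$.

\emph{Step 2.} Define $\gamma\in(\frac12,1)$ by $(1-\gamma)A^2=\frac12\min P$, and put
\[
J=\tau+m^2\psi-\ep e^{-Mx}u^\gamma .
\]
Take $\ep$ so small that $\ep u^\gamma\le A\sqrt u$ and $\ep u^\gamma<u_0'(0)/2$. Then take $m$ so large that $J>0$ at $x=0$, and finally take $M>m^4/\min P$. The function $J$ is positive on the wall and for large $\psi$. At a first zero of $J$ we would have $\cD J\le0$. But at such a point $\tau\le\ep e^{-Mx}u^\gamma$, so that $\tau^2\le A^2u$ by Step 1, and
\begin{align*}
\cD J&=-m^2\tau+\ep e^{-Mx}\big(Mu^{\gamma+1}+\gamma Pu^{\gamma-1}-\gamma(1-\gamma)\tau^2u^{\gamma-2}\big)\\
&\ge\ep e^{-Mx}u^{\gamma-1}\big(Mu^2-m^2u+\tfrac14\min P\big)>0 .
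\end{align*}
Therefore $\tau+m^2\psi\ge c_1u^\gamma$ everywhere, with $c_1=\ep e^{-Mx_0}$.

\emph{Step 3.} For $0\le my<\pi/2$, we have
\[
\pa_y(u\sin my-m\psi\cos my)=(\tau+m^2\psi)\sin my\ge0 ,
\]
and so $m\psi\le u\tan my$. Since $u$ is bounded, there is $y_1\le y_0$ such that
\[
\tau\ge c_1u^\gamma-mu\tan my\ge\tfrac12c_1u^\gamma\qquad\text{for }0\le y\le y_1 .
\]
As $\gamma<1$ and $u>0$ for $y>0$, integration gives a lower bound $u(x,y_1)\ge2\eta_*$. Hence $\tau(x,y_1)$ is bounded below as well.

For small $c$, the function $\tau-c\sqrt u$ is now positive on the parabolic boundary of the strip $\{0\le y\le y_1\}$. At a first zero we would have $\cD(\tau-c\sqrt u)=c(2P-c^2)/(4\sqrt u)>0$, which is impossible.

The constants obtained depend only on $P$, on $\|u_0\|_{C^1_b}$, and on lower bounds for $y_0$, $u_0'(0)$ and $\inf_{y\ge y_0}u_0$. Hence they are uniform.
\end{proof}

The Crocco variables are thus available on $[0,T)\times[0,2\eta_*]$, where
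\begin{equation}\label{eq:tau}
c\sqrt\eta\le\tau\le C,\qquad c\eta^2\le\Psi\le C\eta^{3/2}.
\end{equation}
By interior estimates for \eqref{eq:Cro}, $\tau$ extends smoothly to $(0,T]\times(0,\eta_*]$. Its derivatives have uniform bounds away from $x=0$ and $\eta=0$.

\subsection{Two-sided estimate on $\pa_y^2u$}

\begin{lemma}\label{lem:K}
For each $x_1\in(0,T)$ there is a uniform constant $C$ such that, on $[x_1,T)\times[0,\eta_*]$,
\begin{equation}\label{eq:flat}
|K|\le C,\qquad |g_\eta|\le C\sqrt{\lambda^2+\eta},\qquad |\theta-\lambda^2-2P\eta|\le C\eta\sqrt{\lambda^2+\eta}.
\end{equation}
\end{lemma}

\begin{proof}
For a function $\Theta(x,\eta)$, let
\begin{equation}\label{eq:M}
\cM_\Theta\phi=\phi_x-\Big(\frac{\Theta\phi_\eta}\eta\Big)_\eta-\frac{P\phi_\eta}\eta .
\end{equation}
From $\tau=\eta/\Psi_\eta$ we get $\tau_x=-\theta K_\eta/\eta$. Together with \eqref{eq:K}, this gives
\begin{equation}\label{eq:MK}
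\cM_\theta K=\frac{P'}\tau,\qquad \cM_\theta\Psi=2K-\frac{2P}\tau,\qquad \cM_\theta\frac{\eta^2}\tau=K-\frac{3P}\tau .
\end{equation}
Put $x_2=x_1/2$, $Y=(x-x_2)K-\frac12\Psi$ and $Z=\Psi-2\eta^2/\tau$. Then
\[
\cM_\theta Y=\frac{P+(x-x_2)P'}\tau,\qquad \cM_\theta Z=\frac{4P}\tau .
\]
So $\cM_\theta(\pm Y-MZ)\le0$ for some $M$ depending only on $P$.

By \eqref{eq:tau}, $Z$ is bounded, and so is $Y$ at $x=x_2$. Moreover $Y$ vanishes at $\eta=0$, and it is bounded at $\eta=\eta_*$ by the interior estimates. The maximum principle on $[x_2,T)\times[0,\eta_*]$ gives $|Y|\le C$. Hence $|K|\le C$ for $x\ge x_1$.

By \eqref{eq:K}, $|g_\eta|\le C\tau\le C$. Therefore $\tau^2\le\lambda^2+C\eta$, and the other two estimates follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sep}]
Since $u\le Cy$, the strip $\{y\le y_*\}$ lies in $\{\eta\le\eta_*\}$ for small $y_*$. There $|u_{yy}-P|=\tau|K|\le Cu_y$, and Gronwall's inequality gives the rest of \eqref{eq:wall}. For each $\eta>0$, $\theta(x,\eta)$ converges as $x\to T$. Since $|\theta-\lambda^2|\le C\eta$, so does $\lambda^2$. If $u_0\in\cK$, then $U(x)\ge u(x,y_1)\ge2\eta_*$ for all $x<T$. Thus $T<x_0$, and part 2 of Proposition \ref{prop:ole} applies.
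\end{proof}

Lemma \ref{lem:K} already gives a rate better than the scale-invariant bound \eqref{eq:quarter}. This is the starting point of the next section.

\begin{corollary}\label{cor:38}
If the solution separates, then $\lambda(x)^2\le C(T-x)^{3/4}$ for $x_1\le x<T$, with a uniform constant $C$.
\end{corollary}

\begin{proof}
We may assume that $\eta=\sqrt{T-x}$ is small. Let $P_*=P(T)$. By \eqref{eq:flat} and Young's inequality, for $0<\xi\le\eta$,
\[
\theta(T,\xi)\le2P_*\xi\,(1+C\sqrt\eta),\qquad
\theta(x,\xi)\ge\big(\tfrac12\lambda(x)^2+2P_*\xi\big)(1-C\sqrt\eta).
\]
Since $|\Psi_x|\le C$, we obtain
\begin{align*}
C\eta^2\ge\Psi(T,\eta)-\Psi(x,\eta)
&\ge\int_0^\eta\xi\Big[(2P_*\xi)^{-\frac12}-\big(\tfrac12\lambda^2+2P_*\xi\big)^{-\frac12}\Big]d\xi-C\eta^2\\
&\ge c\,\eta^{3/2}\min(1,\lambda^2/\eta)-C\eta^2 .
\end{align*}
Hence $\lambda^2\le C\eta^{3/2}$.
\end{proof}

\section{The separation rate for a general adverse pressure gradient}

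\begin{theorem}\label{thm:rate}
Assume \eqref{eq:adv}. Let $u_0\in\cO$, and suppose that the solution separates. Then
\[
\pa_yu(x,0)\le C(X^*-x)^{\frac12}\qquad\text{for }0\le x<X^*.
\]
Moreover, exactly one of the following holds.
\begin{itemize}
\item[(a)] There are $c>0$ and an integer $\ell\ge1$ such that, for every $\ep>0$,
\begin{equation}\label{eq:rate}
\pa_yu(x,0)=c\,(X^*-x)^{\frac\ell2}\Big(1+O\big((X^*-x)^{\frac14-\ep}\big)\Big).
\end{equation}
\item[(b)] $\pa_yu(x,0)=O((X^*-x)^N)$ for every $N$.
\end{itemize}
\end{theorem}

\begin{remark}
Together with \eqref{eq:wall}, the theorem shows that the family $\mu^{-1/2}u(X^*-\mu x,\mu^{1/4}y)$ of \cite{E} converges locally uniformly to $P(X^*)y^2/2$ as $\mu\to0$. It also shows that $u_y$ is comparable to $(X^*-x)^{1/4}$ along every curve $y=k(X^*-x)^{1/4}$, $k>0$. In \cite{SWZ}, this size of $u_y$ was found along some sequence of points, assuming an upper bound on $u_{yy}$.
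\end{remark}

We shall deduce the theorem from an expansion for linear equations of the form \eqref{eq:g}.

\subsection{A class of linear equations}

Let
\[
Q_r=[-r^2,0)\times[0,r],\qquad \|V\|_r=\sup_{Q_r}|V|,\qquad \rho=\rho(s,\eta)=\max(\sqrt{|s|},\eta).
\]
We consider operators
\[
L=\pa_s-\frac{a(s,\eta)}\eta\pa_\eta^2+\frac{b(s,\eta)}\eta\pa_\eta ,
\]
where $a$ and $b$ are continuous and $a$ is positive, including at $\eta=0$. A function $V$ is \emph{admissible} if it is bounded and continuous, is smooth away from the wall and the parabolic boundary, and satisfies $V_\eta(s,0)=0$. Here the parabolic boundary $\pa_pQ_r$ consists of the sides $s=-r^2$ and $\eta=r$.

Admissible functions obey the maximum principle. Indeed, on a compact set we have $Le^{M\eta}<0$ for large $M$. If $LV\le0$, then $V+\ep e^{M\eta}$ is a strict subsolution whose $\eta$-derivative is positive on the wall. It can therefore attain its maximum only on the parabolic boundary.

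The model operator is
\[
L_0=\pa_s-2\pa_\eta^2+\frac1\eta\pa_\eta ,
\]
which corresponds to $a=2\eta$ and $b=1$. It annihilates the polynomials
\begin{equation}\label{eq:H}
H_k(s,\eta)=\sum_{j=0}^k\binom kj\frac{(-s)^{k-j}(-\eta^2/8)^j}{(\frac14)_j},\qquad (\tfrac14)_j=\prod_{i=0}^{j-1}\big(\tfrac14+i\big).
\end{equation}
Thus $H_0=1$, $H_1=-s-\eta^2/2$ and $H_k(s,0)=|s|^k$. The function $|s|^{-k}H_k$ is a multiple of the Laguerre polynomial $L_k^{(-3/4)}(\eta^2/(8|s|))$. Hence $H_k(s,\cdot)$ has $k$ simple positive zeros, which are fixed multiples of $\sqrt{|s|}$.

Let $\cP_k=\operatorname{span}(H_0,\dots,H_k)$. By homogeneity, $\|\sum e_iH_i\|_r$ is comparable to $\sum|e_i|r^{2i}$. In particular,
\begin{equation}\label{eq:poly}
\|q\|_{\sigma r}\ge c_k\sigma^{2k}\|q\|_r\qquad\text{for }q\in\cP_k,\ 0<\sigma<1 .
\end{equation}

Write $\mu(s)=a(s,0)$. We say that $L$ is \emph{$\delta$-flat} if, in $Q_1$,
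\[
0<\mu\le\delta,\qquad |a-\mu-2\eta|\le\delta\eta,\qquad |b-1|\le\delta .
\]
The difference $L-L_0$ is singular at the wall. To measure it, we fix $\beta\in(0,\frac12)$ and use the weight
\[
\omega=\eta^{-1-\beta}(\mu+\eta).
\]
In $Q_1$ we have $\omega\ge1$ and $\mu/\eta\le\mu^\beta\omega$. Hence, if $L$ is $\delta$-flat,
\begin{equation}\label{eq:err}
|(L-L_0)h|\le(\mu^\beta+\delta)\,[h]\,\omega,\qquad\text{where}\quad [h]=\sup\big(|h_{\eta\eta}|+|h_\eta|/\eta\big).
\end{equation}
On the other hand, for $\delta\le(1-2\beta)/4$,
\[
L(1-\eta^{2-\beta})=(2-\beta)\eta^{-1-\beta}\big((1-\beta)a-b\eta\big)\ge c_\beta\,\omega .
\]
The function $1-\eta^{2-\beta}$ is admissible. So for admissible $V$, $r\le1$ and $M\ge0$, the maximum principle gives
\begin{equation}\label{eq:MP}
LV\le M\omega\ \text{ in }Q_r\quad\Longrightarrow\quad \sup_{Q_r}V\le\sup_{\pa_pQ_r}V+M/c_\beta .
\end{equation}

\begin{lemma}\label{lem:app}
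For each $k\ge0$ there is $C_k\ge1$ with the following property. For every $\ep>0$ there is $\delta>0$ such that, if $L$ is $\delta$-flat and $V$ is admissible with $|V|\le1$ and $|LV|\le\delta\omega$ in $Q_1$, then some $q\in\cP_k$ satisfies
\[
\|q\|_1\le C_k,\qquad |V-q|\le C_k\rho^{2k+2}+\ep\quad\text{in }Q_{1/2}.
\]
\end{lemma}

\begin{proof}
Let $s_0=-9/16$, and let $\mathcal H$ be the space $H^1$ on $(0,\frac34)$ with the measure $\eta^{-1/2}d\eta$.

\emph{Step 1: the model equation.} Let $h\in C^\infty([s_0,0];\mathcal H)$ satisfy $|h|\le1$ and $L_0h=0$. We understand the equation in the weak form of
\[
\eta^{-1/2}h_s=2(\eta^{-1/2}h_\eta)_\eta,
\]
with the natural boundary condition at $\eta=0$. Then
\begin{equation}\label{eq:int}
h_\eta(s,\eta)=\tfrac12\sqrt\eta\int_0^\eta\xi^{-1/2}h_s(s,\xi)\,d\xi .
\end{equation}
Hence $h$ is admissible and $[h]\le2\sup|h_s|<\infty$.

Every $\pa_s^jh$ solves the same problem. We test its equation with $\zeta^2\pa_s^jh$ and $\zeta^2\pa_s^{j+1}h$, for cut-off functions $\zeta$ vanishing near $\pa_pQ_{3/4}$. Since $\mathcal H\subset L^\infty$, the resulting energy estimates give $\|\pa_s^jh\|_{1/2}\le C_j$, with $C_j$ independent of $h$. Iterating \eqref{eq:int}, we find
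\[
h(s,\eta)=\sum_{j=0}^k\frac{\pa_s^jh(s,0)\,\eta^{2j}}{8^j\,j!\,(\frac14)_j}+O(\eta^{2k+2})\qquad\text{in }Q_{1/2}.
\]
Taylor's formula in $s$ now gives
\begin{equation}\label{eq:Tay}
\Big|h-\sum_{i=0}^k\frac{(-1)^i}{i!}\pa_s^ih(0,0)H_i\Big|\le C_k\rho^{2k+2}\qquad\text{in }Q_{1/2}.
\end{equation}

\emph{Step 2: compactness.} Suppose that the lemma fails for some $\ep$, along a sequence $L_n,V_n$ with $\delta_n\to0$. By interior estimates, a subsequence of $V_n$ converges uniformly on $[s_0,0)\times[d,\frac34]$ for each $d>0$. The limit $h$ is smooth on $[s_0,0]\times(0,\frac34]$, and satisfies $|h|\le1$ and $L_0h=0$ there.

For small $d$, let $\chi(\eta)\in[0,1]$ be smooth, equal to $0$ for $\eta\le d/2$ and to $1$ for $\eta\ge d$. Let $h_d$ be the weak solution of $L_0h_d=0$ in $Q_{3/4}$, with the natural condition at $\eta=0$ and $h_d=\chi h$ on $\pa_pQ_{3/4}$. The difference $h_d-\chi h$ solves a self-adjoint autonomous problem with zero data. Its source is smooth and supported in $\{d/2\le\eta\le d\}$. By Duhamel's formula, $h_d\in C^\infty([s_0,0];\mathcal H)$. The weak maximum principle gives $|h_d|\le1$. So Step 1 applies to $h_d$.

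The function
\[
\Gamma=\Big(\frac{d^2}{s-s_0+d^2}\Big)^{\frac14}\exp\Big(-\frac{\eta^2}{8(s-s_0+d^2)}\Big)
\]
satisfies $L_0\Gamma=0$ and $[\Gamma]<\infty$. Moreover $3\Gamma\ge2$ on $\{s=s_0,\ \eta\le d\}$. For fixed $d$ and $n\to\infty$, we therefore have $|V_n-h_d|\le3\Gamma+o(1)$ on $\pa_pQ_{3/4}$. By \eqref{eq:err}, we also have
\[
L_n\big(\pm(V_n-h_d)-3\Gamma\big)\le o(1)\,\omega_n .
\]
Now \eqref{eq:MP} gives $\|V_n-h_d\|_{1/2}\le3\|\Gamma\|_{1/2}+o(1)\le C\sqrt d+o(1)$. This is less than $\ep$ if $d$ is small and $n$ is large. In view of \eqref{eq:Tay} for $h_d$, we have a contradiction.
\end{proof}

\begin{lemma}\label{lem:three}
Let $2k<\nu'\le\nu<2k+2$. For every small $\sigma>0$ there is $\delta>0$ with the following property. If $L$ is $\delta$-flat and $V$ is admissible with $|LV|\le\delta\|V\|_1$ in $Q_1$, then
\[
\|V\|_\sigma\ge\sigma^\nu\|V\|_1\quad\Longrightarrow\quad\|V\|_{\sigma^2}\ge\sigma^{\nu'}\|V\|_\sigma .
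\]
\end{lemma}

\begin{proof}
Normalize $\|V\|_1=1$, and take $q$ from Lemma \ref{lem:app} with $\ep=\sigma^{4k+4}$. Since $\|V\|_\sigma\ge\sigma^\nu$, for small $\sigma$ we have
\[
\|q\|_\sigma\ge\|V\|_\sigma-2C_k\sigma^{2k+2}\ge\tfrac12\|V\|_\sigma .
\]
By \eqref{eq:poly}, again for small $\sigma$,
\[
\|V\|_{\sigma^2}\ge\|q\|_{\sigma^2}-2C_k\sigma^{4k+4}\ge\big(\tfrac12c_k\sigma^{2k}-2C_k\sigma^{2k+2}\big)\|V\|_\sigma\ge\sigma^{\nu'}\|V\|_\sigma .\qedhere
\]
\end{proof}

\subsection{Expansion at the degenerate point}

We now assume that, in some $Q_{r_0}$ with $r_0\le1$,
\begin{equation}\label{eq:hyp}
0<\mu(s)\le A|s|^{\frac{1+\kappa}2},\qquad |a-\mu-2\eta|\le A\eta\sqrt\rho,\qquad |b-1|\le A\sqrt\rho ,
\end{equation}
where $\kappa\in\{\frac12,1\}$. Put $V_r(s,\eta)=V(r^2s,r\eta)$, and let $L_r$ be the operator with coefficients $r^{-1}a_r$ and $b_r$. Then $L_rV_r=r^2(LV)_r$, and $L_r$ is $A\sqrt r$-flat. If $\omega$ denotes the weight associated with $L_r$, then \eqref{eq:err} gives
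\begin{equation}\label{eq:Lq}
|L_rq_r|\le Cr^{\beta\kappa}\|q\|_r\,\omega\qquad\text{in }Q_1,\quad\text{for }q\in\cP_k .
\end{equation}

\begin{proposition}\label{prop:exp}
Assume \eqref{eq:hyp}, and let $k\ge0$ and $0<\alpha<\kappa/2$. Let $V$ be admissible in $Q_{r_0}$, with
\[
|V|\le A,\qquad |LV|\le A(|V|+\rho^{2k+2}),\qquad V(s,0)=o(|s|^{k-1})\ \text{ as }s\to0 .
\]
Then there is a number $e$ such that
\begin{equation}\label{eq:exp}
|e|\le C,\qquad |V-eH_k|\le C\rho^{2k+\alpha}\quad\text{in }Q_{r_0}.
\end{equation}
If $e=0$, then $|V|\le C_\nu\rho^\nu$ for every $\nu<2k+2$. The constants depend only on $A,r_0,k,\alpha$ and $\nu$.
\end{proposition}

\begin{proof}
Choose $\beta<\frac12$ such that $\ep_1:=(\beta\kappa-\alpha)/2>0$. We argue by induction on $k$. First,
\begin{equation}\label{eq:apr}
\|V\|_r\le Cr^{2k-\ep_1}.
\end{equation}
This is trivial for $k=0$. For $k\ge1$ it follows from the case $k-1$, in which $e=0$ because $V(s,0)=o(|s|^{k-1})$.

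\emph{Step 1: proof of \eqref{eq:exp}.} Let $\nu=2k+\alpha$. Fix $\sigma\le\frac12$ with $2C_k\sigma^{2k+2}\le\sigma^\nu$, and take $\delta$ from Lemma \ref{lem:app} with $\ep=\sigma^{2k+2}$. Let $r_j=\sigma^{j-1}r_1$ for $j\geq 1$, with $r_1$ to be chosen, and let $M=1+Ar_1^{-\nu}$. We construct $q_j\in\cP_k$ such that
\[
\|V-q_j\|_{r_j}\le Mr_j^\nu ,
\]
starting from $q_1=0$. Given $q_j$, write $r=r_j$. By \eqref{eq:Lq} and \eqref{eq:apr},
\[
|L_r(V-q_j)_r|\le\Big(Ar^2\big(\|V\|_r+r^{2k+2}\big)+Cr^{\beta\kappa}\big(\|V\|_r+Mr^\nu\big)\Big)\omega\le C'r^{\ep_1}Mr^\nu\omega ,
\]
where $C'$ does not depend on $r_1$ or $j$. Choose $r_1\le r_0$ such that $C'r_1^{\ep_1}\le\delta$ and $A\sqrt{r_1}\le\delta$. Lemma \ref{lem:app}, applied to $(V-q_j)_r/(Mr^\nu)$, then yields $q_{j+1}$, and $\|q_{j+1}-q_j\|_{r_j}\le C_kMr_j^\nu$.

Since $\nu>2k$, the coefficients of $q_j$ converge, and the limit $q$ satisfies $\|q-q_j\|_{r_j}\le Cr_j^\nu$. Hence $|V-q|\le C\rho^\nu$. By \eqref{eq:apr}, $q$ is a multiple of $H_k$.

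\emph{Step 2: the case $e=0$.} Let $\nu'=2k+\alpha/2$ and $\nu'\le\nu<2k+2$, and take $\sigma,\delta$ from Lemma \ref{lem:three}. Choose $r_1\le r_0$ such that $A(1+\sigma^{-\nu})\sqrt{r_1}\le\delta$. Put $r_j=\sigma^{j-1}r_1$ and $N_j=r_j^{-\nu}\|V\|_{r_j}$.

Suppose that $N_{j+1}\ge\max(1,N_j)$ for some $j$. Then $\|V\|_{r_j}\ge\|V\|_{r_{j+1}}\ge\sigma^\nu r_j^\nu$, and so $|L_{r_j}V_{r_j}|\le\delta\|V\|_{r_j}$. Lemma \ref{lem:three} gives
\[
\|V\|_{r_{j+2}}\ge\sigma^{\nu'}\|V\|_{r_{j+1}}.
\]
In particular $N_{j+2}\ge\max(1,N_{j+1})$, and the argument can be repeated. It follows that $\|V\|_{r_i}\ge cr_i^{\nu'}$ for all $i>j$, with $c>0$. This contradicts $|V|\le C\rho^{2k+\alpha}$. Therefore $N_j\le\max(1,N_1)$ for all $j$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rate}}

We first remove the source term in \eqref{eq:g}. That equation can be written as
\[
\eta g_x+2P'\eta^2=(2P\eta+g)g_{\eta\eta}-Pg_\eta-\tfrac12g_\eta^2 .
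\]
Given $k\ge1$, we insert $\bar g=\sum_{j=3}^{2k+3}a_j(x)\eta^j$ and compare the coefficients of $\eta^{j-1}$. This determines $Pj(2j-3)a_j$ in terms of $P'$ and of the $a_i$, $a_i'$ with $i\le j-2$. We obtain smooth coefficients, depending only on $P$, for which $\bar g$ satisfies the equation up to $O(\eta^{2k+3})$. If $P$ is constant, then $\bar g=0$.

The difference $G=g-\bar g$ satisfies $G(x,0)=\lambda^2$, $G_\eta(x,0)=0$ and
\[
\eta G_x=\theta G_{\eta\eta}-\big(P+\tfrac12g_\eta+\tfrac12\bar g_\eta\big)G_\eta+\bar g_{\eta\eta}G+O(\eta^{2k+3}).
\]
Let $P_*=P(T)$, and set
\[
s=P_*(x-T),\qquad a=\theta/P_*,\qquad b=\big(P+\tfrac12g_\eta+\tfrac12\bar g_\eta\big)/P_* .
\]
Since $\bar g_{\eta\eta}=O(\eta)$, we have $|LG|\le C(|G|+\eta^{2k+2})$. By Lemma \ref{lem:K} and Corollary \ref{cor:38}, condition \eqref{eq:hyp} holds with $\kappa=\frac12$.

Proposition \ref{prop:exp} with $k=1$, evaluated at $\eta=0$, gives $\lambda^2\le C|s|$. This is the first assertion of the theorem. It also shows that \eqref{eq:hyp} holds with $\kappa=1$, so that any $\alpha<\frac12$ is allowed.

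Suppose that (b) fails. Let $\ell\ge1$ be the smallest integer for which $\lambda^2$ is not $o(|s|^\ell)$. Proposition \ref{prop:exp} with $k=\ell$ gives
\begin{equation}\label{eq:Gexp}
G=eH_\ell+O(\rho^{2\ell+\alpha})\qquad\text{for every }\alpha<\tfrac12 .
\end{equation}
At $\eta=0$ this reads $\lambda^2=e|s|^\ell+O(|s|^{\ell+\alpha/2})$. The choice of $\ell$ forces $e>0$, and (a) follows.\qed

\medskip

We record the case $k=1$ for later use. The limit
\[
\fc(u_0)=\lim_{x\to T}\frac{\lambda(x)^2}{T-x}\in[0,\infty)
\]
exists. Since $\bar g=O(\eta^3)$, we have near $(T,0)$, with uniform constants,
\begin{equation}\label{eq:k1}
\fc\le C,\qquad\Big|g-\fc\,\Big(T-x-\frac{\eta^2}{2P_*}\Big)\Big|\le C\rho^{9/4},\qquad\text{and}\qquad |g|\le C\rho^3\ \text{ if }\fc=0 .
\end{equation}

\section{Local behavior near the separation}

In this section $P\equiv1$. We exclude alternative (b) and describe the solution near the separation point.

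\begin{theorem}\label{thm:class}
Let $P\equiv1$ and $u_0\in\cO$. Suppose that the solution separates, which is always the case if $u_0\in\cK$. Then there are $c>0$ and an integer $\ell\ge1$ for which \eqref{eq:rate} holds. Moreover, for every $\ep>0$, we have near $(X^*,0)$
\begin{gather}
u_y^2=2u+c^2H_\ell(x-X^*,u)+O\big((X^*-x+u^2)^{\ell+\frac14-\ep}\big),\label{eq:loc}\\
\lim_{x\to X^*}u(x,y)=\frac{y^2}2+\frac{(-1)^\ell c^2}{(8\ell-2)\,32^\ell\,(\frac14)_\ell}\,y^{4\ell}+O(y^{4\ell+1-\ep}).\label{eq:term}
\end{gather}
If $u_0\in\cK$, then $\ell$ is at most the number of sign changes of $(u_0')^2-2u_0$ on $[0,\infty)$.
\end{theorem}

\begin{remark}
By \cite[Theorems 1.1 and 1.2]{DGIM}, every $\ell\ge1$ occurs for some $u_0\in\cO$. For those solutions the profile at the separation was known to be $y^2/2+O(y^{2\ell+1})$. For $\ell=1$, the right-hand side of \eqref{eq:term} begins with $y^2/2-c^2y^4/48$.
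\end{remark}

We now have $s=x-T$, $G=g$, $L=\cL$ and $\cL g=0$, and \eqref{eq:hyp} holds with $\kappa=1$. We regard $\cL$ as a fixed linear operator. The plan is to compare $g$ with another solution of $\cL V=0$ whose order of vanishing is high but finite.

\begin{lemma}\label{lem:mode}
For each $k\ge1$ there is an admissible solution of $\cL V=0$ in some $Q_r$ such that $V=H_k+O(\rho^{2k+\frac14})$.
\end{lemma}

\begin{proof}
\emph{Step 1.} We claim that $b=\theta_\eta/2$ satisfies $|b_\eta|\le C/\eta$ when $x$ stays in a compact subset of $(0,T)$. Consider \eqref{eq:f} near $\psi=\psi_0$, and rescale $x$ by $\psi_0^{3/2}$ and $\psi$ by $\psi_0$. The rescaled equation has a bounded zeroth order coefficient. Its leading coefficient $\sqrt{w/\psi_0}$ is Lipschitz and bounded above and below, independently of $\psi_0\le1$. Since $f$ is bounded, interior estimates give $|f_\psi|\le C/\psi$. As $\psi$ is comparable to $\eta^2$ and $2b_\eta=f_\psi\,\eta/\tau$, the claim follows.

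\emph{Step 2.} Let $r$ be small and $q\in\cP_k$. We construct an admissible $V^q$ with
\begin{equation}\label{eq:Vq}
L_rV^q=0\ \text{ in }Q_1,\qquad\|V^q-q\|_1\le Cr^\beta\|q\|_1 .
\end{equation}
In this step $a,b$ denote the coefficients of $L_r$. Let $V^n$ solve $L_rV^n=0$ in $Q_1\cap\{\eta\ge1/n\}$, with $V^n=q$ on $\pa_pQ_1$ and $V^n_\eta=q_\eta$ on $\eta=1/n$. This problem is uniformly parabolic and has smooth coefficients. By \eqref{eq:Lq} and comparison with a multiple of $1-\eta^{2-\beta}$, $V^n$ satisfies the bound in \eqref{eq:Vq}. By the standard parabolic estimates, a subsequence converges locally uniformly in $Q_1\cap\{\eta>0\}$ to a solution $V^q$.

It remains to check the condition on the wall. Fix $s_1<0$. The function $W=V^n_\eta$ solves
\[
W_s=\pa_\eta\Big(\frac{aW_\eta-bW}\eta\Big).
\]
By Step 1, $\pa_\eta(a/\eta-b)=-a/\eta^2+O(1/\eta)$ is negative for $s\le s_1$ and $\eta\le\eta_1$, if $\eta_1=\eta_1(s_1)$ is small. So the function $\eta$ is a supersolution there. We have $|W|\le C\eta$, independently of $n$, at $s=-1$, at $\eta=1/n$, and (by Schauder estimates) at $\eta=\eta_1$. Hence $|V^q_\eta|\le C\eta$ on $[-1,s_1]\times(0,\eta_1]$, and $V^q$ is admissible.

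Carrying out the construction on a basis of $\cP_k$, we may assume that $q\mapsto V^q$ is linear.

\emph{Step 3.} Take $\sigma<c_k/2$ and $\delta$ from Lemma \ref{lem:three}, with $\nu=\nu'=2k+1$. If $r$ is small, then by \eqref{eq:poly} and \eqref{eq:Vq} the space $E=\{V^q:q\in\cP_k\}$ has dimension $k+1$, and $\|V\|_\sigma\ge\sigma^{2k+1}\|V\|_1$ for all $V\in E$. Repeated use of Lemma \ref{lem:three} gives
\begin{equation}\label{eq:low}
\|V\|_{\sigma^j}\ge\sigma^{(2k+1)j}\|V\|_1\qquad\text{for }V\in E,\ j\ge1 .
\end{equation}
Let $E_i=\{V\in E:V(s,0)=o(|s|^{i-1})\}$, so that $E_0=E$. By Proposition \ref{prop:exp}, $E_{i+1}$ is the kernel of a linear functional on $E_i$. Hence $E_k$ contains some $V\ne0$, and $V=eH_k+O(\rho^{2k+1/4})$. If $e$ were zero, the proposition would give $V=O(\rho^{2k+3/2})$, contrary to \eqref{eq:low}. We conclude by scaling back and normalizing.
\end{proof}

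The next lemma is a form of Sturm's principle. The argument is classical; compare \cite{Ma}.

\begin{lemma}\label{lem:sturm}
Let $0<x_1<x_2<T$, and let $r(x)>0$ be continuous. Suppose that the Crocco variables are defined on $\Omega=\{x_1\le x\le x_2,\ 0\le\eta\le r(x)\}$. Let $\ep\ge0$, and let $V$ be an admissible solution of $\cL V=0$ in $\Omega$ with $|V|>\ep$ on $\eta=r(x)$. If $V(x_2,\cdot)$ is alternately greater than $\ep$ and less than $-\ep$ at $k+1$ increasing points, then $V(x_1,\cdot)$ has the same property.
\end{lemma}

\begin{proof}
Consider the connected component of $\{|V|>\ep\}\subset\Omega$ containing one of the given points. By the maximum principle of Section 4.1, applied on this component, it meets the side $x=x_1$ or the side $\eta=r(x)$. In the second case it contains that whole side, so it again meets $x=x_1$.

Thus each given point is joined to $x=x_1$ by a path on which $|V|>\ep$. Consecutive paths are disjoint, because $V$ has opposite signs on them. Their endpoints on $x=x_1$ are therefore in the same order as the given points.
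\end{proof}

\begin{lemma}\label{lem:nonzero}
The function $g(T,\cdot)$ does not vanish identically on any interval $(0,r)$.
\end{lemma}

\begin{proof}
Let $I=(0,\psi_1)$ be the largest interval such that $w$ is bounded below by a positive constant on $[T/2,T)\times I'$, for each compact $I'\subset I$. By \eqref{eq:tau}, $\psi_1>0$. Interior estimates show that $w$ is smooth up to $x=T$ on $I$. Locally in $I$, it can be continued slightly beyond $T$ by solving a Dirichlet problem.

A smooth solution of a parabolic equation $w_x=F(w,w_\psi,w_{\psi\psi})$ with $F$ analytic is analytic in $\psi$ \cite{Fr,KN}. So $w(T,\cdot)$ is analytic on $I$.

If $g(T,\cdot)=0$ near $0$, then $w(T,\psi)=\frac14(6\psi)^{4/3}$ near $0$, and hence on all of $I$. Since $|w_\psi|\le C$ by Lemma \ref{lem:mono}, a finite $\psi_1$ could not be maximal. So $\psi_1=\infty$, which contradicts the boundedness of $w$.
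\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
\emph{Step 1: the order is finite.} By Lemma \ref{lem:nonzero}, there is $r_0\in(0,\eta_*)$ with $g(T,r_0)\ne0$. Then $g(x,r_0)\neq0$ for $x$ close to $T$.

We use Angenent's theorem \cite{An}. It concerns a solution of a one-dimensional linear uniformly parabolic equation with smooth coefficients, which does not vanish on the lateral sides of a rectangle. The number of its zeros is finite after the initial time, is nonincreasing, and drops whenever there is a multiple zero. On compact intervals of $x<T$, we have $g>0$ near $\eta=0$, so the theorem applies to $g$. Hence there is $N$ such that, for all $x$ close to $T$, $g(x,\cdot)$ has exactly $N$ zeros in $[0,r_0]$, all simple.

Suppose that (b) holds. By Proposition \ref{prop:exp}, $g=O(\rho^\nu)$ for every $\nu$. Take $V$ and $r$ from Lemma \ref{lem:mode} with $k=N+1$. By Lemma \ref{lem:nonzero}, we can choose $r_1<\min(r,r_0)$ with $g(T,r_1)\ne0$. We then choose $x_1$ close to $T$, so that in particular $|g(x,r_1)|$ has a positive lower bound on $[x_1,T]$.

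For small $\delta>0$, the solution $g-\delta V$ does not vanish on $[x_1,T)\times\{r_1\}$. At $x=x_1$ it has at most $N$ zeros in $[0,r_1]$, because the zeros of $g(x_1,\cdot)$ are simple and interior. On the other hand,
\[
g-\delta V=-\delta H_k+O(\rho^{2k+\frac14}).
\]
So $g-\delta V$ changes sign at least $k=N+1$ times when $x$ is close enough to $T$. This contradicts Lemma \ref{lem:sturm}. Therefore (a) holds.

\emph{Step 2: the profile.} Estimate \eqref{eq:loc} is \eqref{eq:Gexp}, with $e=c^2$. By \eqref{eq:tau} and dominated convergence, we may let $x\to T$ in the identity $y=\int_0^u\tau(x,\eta)^{-1}d\eta$. Thus $u(T,y)=\lim_{x\to T}u(x,y)$ exists for small $y$. With $e'=(-1)^\ell c^2/(8^\ell(\frac14)_\ell)$, it satisfies
\[
y=\int_0^u\frac{d\eta}{\sqrt{2\eta+e'\eta^{2\ell}+O(\eta^{2\ell+\alpha})}}
=\sqrt{2u}-\frac{e'\,u^{2\ell-\frac12}}{2^{3/2}(4\ell-1)}+O(u^{2\ell-\frac12+\alpha})
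\]
for every $\alpha<\frac12$. Inverting this relation gives \eqref{eq:term}.

\emph{Step 3: the bound on $\ell$.} Let $u_0\in\cK$. By the strong maximum principle, $\tau>0$ for $x>0$, so the Crocco variables are global there. Fix $x_2$ so close to $T$ that, by \eqref{eq:loc}, $g(x_2,\cdot)$ has alternating signs at $\ell+1$ points.

As $\psi\to\infty$, we have $w\to U^2$ uniformly on $[0,x_2]$, while $w_{\psi\psi}$ stays bounded. Hence $w_\psi\to0$ uniformly. So $g=\frac14w_\psi^2-2\sqrt w\le-U(x_2)$ on a line $\psi=R$, with $R$ large.

We apply Lemma \ref{lem:sturm} with $r(x)=\sqrt{w(x,R)}$ and a fixed small $\ep>0$, and let $x_1\to0$. Since $g$ is uniformly continuous in $(x,\psi)\in[0,x_2]\times[0,R]$, its initial value $(u_0')^2-2u_0$ has at least $\ell$ sign changes.
\end{proof}

\section{Genericity of the Goldstein singularity}

We return to a general pressure and consider monotone data, which all separate. Goldstein's law is the statement $\fc(u_0)>0$, that is, \eqref{eq:rate} with $\ell=1$.

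\begin{theorem}\label{thm:gen}
Assume \eqref{eq:adv}, and let $\cK_G=\{u_0\in\cK:\fc(u_0)>0\}$.
\begin{itemize}
\item[1.] $\cK_G$ is open in $\cK$, and $X^*$ and $\fc$ are continuous on it.
\item[2.] Let $u_0\in\cK$. Let $\chi\in C_c^\infty((0,\infty))$ be nonnegative, nonzero and supported in $\{w_0'>0\}$. For small $|t|$, let $u_0^t\in\cK$ be the datum whose von Mises transform is $w_0+t\chi$. Then $u_0^t\in\cK_G$ for almost every such $t$. In particular, $\cK_G$ is dense in $\cK$.
\item[3.] If $p''\ge0$, then every $u_0\in\cK$ with $u_0''\le p'(0)$ belongs to $\cK_G$.
\end{itemize}
\end{theorem}

For $u_0\in\cK$, monotonicity and \eqref{eq:tau} give, with a uniform constant,
\begin{equation}\label{eq:wlow}
\sqrt w\ge c\min(\psi^{2/3},1)\qquad\text{for }0\le x<T .
\end{equation}
So interior estimates apply to $w$ for all $\psi>0$, up to $x=T$. Below, a tilde or an index $n$ marks the quantities associated with another datum.

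\subsection{Comparison of solutions}

The third part of the next lemma is essentially contained in \cite[Sections 5 and 6]{SWZ}.

\begin{lemma}\label{lem:comp}
Let all the data below belong to $\cK$.
\begin{itemize}
\item[1.] If $\tilde w_0\le w_0$, then $\tilde T\le T$ and $\tilde w\le w$.
\item[2.] If $u_0^n\to u_0$, then $\liminf T_n\ge T$. Moreover, for each $x\in(0,T)$, $g^n(x,\cdot)\to g(x,\cdot)$ uniformly on $[0,\eta_*]$.
\item[3.] If $P'\ge0$ and $u_0''\le P(0)$, then $f<0$ on $(0,T]\times(0,\infty)$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider an operator $\pa_x-A_1\pa_\psi^2-A_0$ on $[0,X]\times(0,\infty)$, with
\[
A_1\ge c\min(\psi^{2/3},1),\qquad |A_0|\le C(1+\psi^{-1}).
\]
The functions $B_0=1+\psi^{1/4}$ and $B_1=\psi(1+\psi^{1/4})^{-4}$ are concave. Near $\psi=0$ they satisfy
\[
A_1|B_0''|\ge c\psi^{-13/12},\qquad |A_0|B_0\le C\psi^{-1},\qquad A_1|B_1''|\ge c\psi^{-1/12},\qquad |A_0|B_1\le C .
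\]
Hence $e^{Mx}B_0$ and $e^{Mx}B_1$ are strict supersolutions, for some $M$ depending only on $c$ and $C$. Since $B_0\ge1$ and $B_0\to\infty$, the comparison principle holds for bounded continuous functions.

The difference $h=w-\tilde w$ solves
\begin{equation}\label{eq:h}
h_x=\sqrt{\tilde w}\,h_{\psi\psi}+\frac{w_{\psi\psi}}{\sqrt w+\sqrt{\tilde w}}\,h .
\end{equation}
The last coefficient is at most $2|u_{yy}|/w$ in absolute value. By \eqref{eq:wlow}, this equation is therefore of the above type. In part 1 we get $h\ge0$. Hence $\tilde\lambda\le\lambda$, and so $\tilde T\le T$.

In part 2, $w_0^n\to w_0$ in $C^1_{\rm loc}([0,\infty))$. The convergence is also uniform, since these functions are monotone and have the same limit at infinity. So $|w_0^n-w_0|\le\ep_nB_1$ with $\ep_n\to0$. Given $X<T$, comparison gives
\[
|w^n-w|\le\ep_ne^{Mx}B_1\qquad\text{for }x<\min(X,T_n),
\]
with $M$ independent of $n$. In particular $|\lambda_n-\lambda|\le C\ep_n$ there. Since $\lambda_n$ vanishes at $T_n$, we have $T_n>X$ for large $n$. Interior estimates give the convergence of $g^n$ for $\eta>0$, and \eqref{eq:flat} makes it uniform.

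In part 3, the comparison principle for \eqref{eq:f} gives $f\le0$. As $u_0$ is bounded, $f(0,\cdot)\not\equiv0$. The strong maximum principle completes the proof.
\end{proof}

We also need a lemma of Hopf type at the separation point.

\begin{lemma}\label{lem:hopf}
Let $u_0\in\cK$. There are $R,r>0$, with $r\le\eta_*$ and $r/R<T/2$, such that the following holds for every $\tilde u_0\in\cK$ close to $u_0$ with $\tilde T\le T$, including $\tilde u_0=u_0$. Let
\[
\Delta=\{(x,\eta):x<\tilde T,\ R(T-x)\le\eta\le r\}.
\]
Suppose that $D\ge0$ and $\cM_{\tau\tilde\tau}D\ge0$ in $\Delta$, and that $D\ge\ep$ on $\Delta\cap\{\eta=r\}$. Then
\[
D\ge\ep\,(\eta/r)^{3/4}\big(1-R(T-x)/\eta\big)^2\qquad\text{in }\Delta .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:k1}, $\lambda^2+\tilde\lambda^2\le C\eta/R$ in $\Delta$. So by \eqref{eq:flat}, both $\tau\tilde\tau/\eta$ and $(\tau\tilde\tau)_\eta$ equal $2P+O(R^{-1}+\sqrt r)$ there. Let $z=R(T-x)/\eta\in[0,1]$ and $\phi=\eta^{3/4}(1-z)^2$. A direct computation gives
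\[
2\phi_{\eta\eta}+\frac{\phi_\eta}\eta=\frac{3-6z+35z^2}8\,\eta^{-5/4}\ge\frac14\eta^{-5/4},\qquad \phi_x\le2Rr\,\eta^{-5/4}.
\]
Therefore
\[
\cM_{\tau\tilde\tau}\phi\le\Big(-\frac P4+2Rr+C\big(R^{-1}+\sqrt r\big)\Big)\eta^{-5/4}.
\]
This is negative if we take $R$ large and then $r$ small. Since $\phi=0$ on $\eta=R(T-x)$ and $\phi\le r^{3/4}$ on $\eta=r$, the maximum principle gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gen}}

\emph{Part 1.} Let $u_0^n\to u_0\in\cK_G$. We first show that $T_n\to T$. Put $m=\fc(u_0)/(16P_*)$, where $P_*=P(T)$. By \eqref{eq:k1}, $g(T,\eta)\le-4m\eta^2$ on $[0,r]$ if $r$ is small. For $\ep>0$ and $x_1<T$, let
\[
\Phi=\ep-mP_*(x-x_1)-m\eta^2 .
\]
By \eqref{eq:flat} and Young's inequality, $2\theta^n/\eta-\theta^n_\eta\ge2P-C\sqrt\eta$. Hence, for $\eta\le r$ and $|x-T|\le d$,
\[
\cL_n\Phi=m\Big(\frac{2\theta^n}\eta-\theta^n_\eta-P_*\Big)\ge\tfrac12mP_*\ge-2P'\eta=\cL_ng^n,
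\]
provided that $r$ and $d$ are small, independently of $n$.

Fix such an $r$. Interior estimates bound $|g_x(x,r)|$ and $|g^n_x(x,r)|$ by a constant $C_r$ for $x\ge T/2$. We decrease $d$ so that $3C_rd\le mr^2$ and $2P_*d\le r^2$.

Let $\ep<mP_*d$. Take $x_1\in(T-d,T)$ close to $T$, and then $n$ large. By Lemma \ref{lem:comp}, $g^n\le\Phi$ at $x=x_1$. For $x_1\le x<\min(T_n,T+d)$ we also have
\[
g^n(x,r)\le g(T,r)+3C_rd+o(1)\le-2mr^2\le\Phi(x,r).
\]
The maximum principle gives $0<\lambda_n(x)^2\le\ep-mP_*(x-x_1)$ for these $x$. Hence $T_n\le T+\ep/(mP_*)$. Together with Lemma \ref{lem:comp}, this proves that $T_n\to T$.

By \eqref{eq:k1},
\[
\Big|\frac{\lambda_n(x)^2}{T_n-x}-\fc(u_0^n)\Big|\le C(T_n-x)^{1/8},
\]
with $C$ independent of $n$. Letting $n\to\infty$ and then $x\to T$, we obtain $\fc(u_0^n)\to\fc(u_0)$.

\smallskip
\emph{Part 2.} The datum $u_0^t$ coincides with $u_0$ near the wall, and with a translate of $u_0$ for large $y$. It belongs to $\cK$ and depends continuously on $t$. By Lemma \ref{lem:comp}, its separation point $T(t)$ is nondecreasing and left continuous in $t$. A monotone function has a finite derivative almost everywhere. So it suffices to show that the left derivative of $T(\cdot)$ is infinite whenever $\fc(u_0^t)=0$.

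Fix such a $t$, and let $\tilde t<t$ be close to it. Quantities without a tilde now refer to $u_0^t$. Take $R,r$ from Lemma \ref{lem:hopf}.

The function $h=(w-\tilde w)/(t-\tilde t)$ is a nonnegative solution of \eqref{eq:h} with initial value $\chi$. On $[0,\tilde T)\times I$, with $I\subset(0,\infty)$ compact, this equation is uniformly parabolic with bounded coefficients, independently of $\tilde t$. Choose an interval $[\psi_1,\psi_2]$ on which $\chi>0$. On it, comparison gives
\[
h\ge ce^{-Mx}\sin\frac{\pi(\psi-\psi_1)}{\psi_2-\psi_1}.
\]
By Harnack's inequality, $h\ge c_I>0$ on $[T/2,\tilde T)\times I$ for every compact $I$.

Let $D=\tilde\Psi-\Psi\ge0$. Since $\tau-\tilde\tau=\tau\tilde\tau D_\eta/\eta$, \eqref{eq:K} gives $\cM_{\tau\tilde\tau}D=0$. Moreover,
\[
(w-\tilde w)(x,\tilde\Psi)=w(x,\tilde\Psi)-w(x,\Psi)\le CD .
\]
By \eqref{eq:tau}, $\tilde\Psi(x,r)$ stays in a fixed compact subset of $(0,\infty)$. So $D(x,r)\ge c(t-\tilde t)$ for $T/2\le x<\tilde T$.

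Put $d=T-\tilde T$, which tends to $0$ as $\tilde t\uparrow t$. By \eqref{eq:k1} and $\fc(u_0^t)=0$, we have $|g(\tilde T,\xi)|\le C(d^{3/2}+\xi^3)$ and $|\tilde g(\tilde T,\xi)|\le C\xi^2$. For small $\eta>2Rd$, Lemma \ref{lem:hopf} and \eqref{eq:tau} now give
\[
c(t-\tilde t)\eta^{3/4}\le D(\tilde T,\eta)\le C\int_0^\eta\xi^{-1/2}|g-\tilde g|(\tilde T,\xi)\,d\xi\le C\sqrt\eta\,(d^{3/2}+\eta^2).
\]
If $d$ were zero, this would fail as $\eta\to0$. So $d>0$, and the choice $\eta=d^{3/4}$ yields
\[
t-\tilde t\le C\big(T(t)-T(\tilde t)\big)^{21/16}.
\]
Hence the left derivative at $t$ is infinite.

\smallskip
\emph{Part 3.} By Lemma \ref{lem:comp} and \eqref{eq:K}, $K=-f/(2\tau)$ is positive on $(0,T]\times(0,\eta_*]$. By \eqref{eq:MK}, $\cM_\theta K\ge0$. Lemma \ref{lem:hopf} with $\tilde u_0=u_0$ gives $K(T,\eta)\ge c\eta^{3/4}$ for small $\eta$. Hence
\[
g_\eta(T,\eta)=-2\tau K\le-c\eta^{5/4},\qquad\text{and so}\qquad g(T,\eta)\le-c\eta^{9/4}.
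\]
By the last estimate in \eqref{eq:k1}, this is incompatible with $\fc(u_0)=0$.\qed

\begin{thebibliography}{99}

\bibitem{An} S. Angenent, \emph{The zero set of a solution of a parabolic equation}, J. Reine Angew. Math. 390 (1988), 79--96.

\bibitem{Ca} L. A. Caffarelli, \emph{Interior a priori estimates for solutions of fully non-linear equations}, Ann. of Math. 130 (1989), 189--213.

\bibitem{DM} A.-L. Dalibard and N. Masmoudi, \emph{Separation for the stationary Prandtl equation}, Publ. Math. Inst. Hautes \'Etudes Sci. 130 (2019), 187--297.

\bibitem{DGIM} K. G. Duong, T.-E. Ghoul, S. Iyer and Y. Maekawa, \emph{Boundary-layer separation beyond the square-root law}, arXiv:2610.01689.

\bibitem{E} W. E, \emph{Boundary layer theory and the zero-viscosity limit of the Navier--Stokes equation}, Acta Math. Sin. (Engl. Ser.) 16 (2000), 207--218.

\bibitem{FRS} A. Figalli, X. Ros-Oton and J. Serra, \emph{Generic regularity of free boundaries for the obstacle problem}, Publ. Math. Inst. Hautes \'Etudes Sci. 132 (2020), 181--292.

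\bibitem{Fr} A. Friedman, \emph{On the regularity of the solutions of nonlinear elliptic and parabolic systems of partial differential equations}, J. Math. Mech. 7 (1958), 43--59.

\bibitem{G} S. Goldstein, \emph{On laminar boundary-layer flow near a position of separation}, Quart. J. Mech. Appl. Math. 1 (1948), 43--69.

\bibitem{KN} D. Kinderlehrer and L. Nirenberg, \emph{Analyticity at the boundary of solutions of nonlinear second-order parabolic equations}, Comm. Pure Appl. Math. 31 (1978), 283--338.

\bibitem{Li} G. M. Lieberman, \emph{Second Order Parabolic Differential Equations}, World Scientific, 1996.

\bibitem{Ma} H. Matano, \emph{Nonincrease of the lap-number of a solution for a one-dimensional semilinear parabolic equation}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 29 (1982), 401--441.

\bibitem{MS} S. Matsui and T. Shirota, \emph{On separation points of solutions to Prandtl boundary layer problem}, Hokkaido Math. J. 13 (1984), 92--108.

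\bibitem{MiS} N. Mizoguchi and P. Souplet, \emph{Complete classification of gradient blow-up and recovery of boundary condition for the viscous Hamilton--Jacobi equation}, arXiv:2110.12934.

\bibitem{OS} O. A. Oleinik and V. N. Samokhin, \emph{Mathematical Models in Boundary Layer Theory}, Chapman \& Hall/CRC, 1999.

\bibitem{SWZ} W. Shen, Y. Wang and Z. Zhang, \emph{Boundary layer separation and local behavior for the steady Prandtl equation}, Adv. Math. 389 (2021), 107896. Statements and section numbers refer to the 2019 preprint, arXiv:1904.08055.

\bibitem{Si} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983), 525--571.

\bibitem{St} K. Stewartson, \emph{On Goldstein's theory of laminar separation}, Quart. J. Mech. Appl. Math. 11 (1958), 399--410.

\end{thebibliography}

\end{document}
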